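\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\aA}{\mathbb{A}}
\newcommand{\gG}{\mathbb{G}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\GL}{\operatorname{GL}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{The sharp bound for linear subspaces of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^n$ be any smooth complex hypersurface of degree $d$, and let $k\ge3$. Assume that $d\ge 10k$, or that $d$ exceeds an absolute constant. We show that the scheme of $k$-planes in $X$ has the expected dimension whenever $n\ge\binom{d+k-1}{k}$. This bound on $n$ is optimal. For $n>\binom{d+k-1}{k}+k$ the scheme is also irreducible and normal.
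\end{abstract}

\maketitle

\section{Introduction}

All varieties are complex, and cohomology has complex coefficients. For a hypersurface $X\subset\PP^n$ of degree $d$, let $F_k(X)\subset\gG(k,n)$ be its scheme of $k$-planes. Put
\[ M=\binom{d+k}{k},\qquad N=\binom{d+k-1}{k},\qquad L=M-N=\binom{d+k-1}{k-1}=\frac{kN}{d}. \]
The scheme $F_k(X)$ is the zero locus of a section of the rank $M$ bundle $S^d\mathcal S^*$, where $\mathcal S$ is the tautological subbundle. Its expected dimension is therefore $(k+1)(n-k)-M$.

\begin{question}\label{q-main}
How large must $n$ be for $F_k(X)$ to have the expected dimension for every smooth $X$?
\end{question}

Harris, Mazur and Pandharipande \cite{HMP} showed that some bound depending only on $d$ and $k$ works. Beheshti and Riedl \cite{BR} proved that $F_k(X)$ is irreducible of the expected dimension for $n\ge 2N+k$. For lines, Yu \cite{Yu} recently settled the de Jong--Debarre Conjecture, which gives the answer $n\ge d$. For $k\ge2$, the bound of \cite{BR} is the best that we know of in the literature. The circle method gives a bound exponential in $d$, which also holds in characteristic greater than $d$ \cite{Mishra}.

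Fermat hypersurfaces show that $n\ge N$ is necessary (Proposition \ref{prop-example}). We prove that it is sufficient under the hypothesis
\begin{equation}\tag{H}
k\ge3\qquad\text{and}\qquad d\ge\min\{10k,\,d_0\}.
\end{equation}
Here $d_0\ge30$ is an absolute constant, fixed in Section \ref{sec-large}.

\begin{theorem}[cf Corollary \ref{cor-dim} and Theorem \ref{thm-irr}]\label{thm-intro}
Assume {\rm(H)}, and let $X\subset\PP^n$ be a smooth hypersurface of degree $d$. Then $F_k(X)$ has the expected dimension if
\[ n\ge\binom{d+k-1}{k}, \]
and this bound is optimal. If $n\ge\binom{d+k-1}{k}+k+1$, then $F_k(X)$ is also irreducible and normal.
\end{theorem}

In particular, for $d\ge d_0$ this answers Question \ref{q-main} exactly for all $k\ge3$ at once. We also find the optimal bound for hypersurfaces whose singular locus has a given dimension (Corollary \ref{cor-sing}). We expect $n\ge N$ to suffice for all $d\ge3$ and all $k$, but our argument does not reach $k=2$ or the small degrees excluded by (H). Irreducibility can fail for $n=N$, and we leave it open for $N<n\le N+k$.

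The dimension bound comes from a statement about cohomology classes.

\begin{theorem}[cf Theorem \ref{thm-class}]
Assume {\rm(H)} and $n\ge N$, and let $X$ be smooth. If a subvariety of $F_k(X)$ has codimension less than $n+L$ in $\gG(k,n)$, then its class is divisible by $c_M(S^d\mathcal S^*)$.
\end{theorem}

In codimension at most $n$, divisibility follows by restricting Hodge classes to a diagonal, in the spirit of the holomorphic Lefschetz fixed point formula. To go further, we study all linear combinations of the $M$ equations of $F_k(X)$. Outside a set of codimension $L-1$ and one explicit family, the complement of such a hypersurface has no unexpected cohomology in the relevant degrees. We deduce this from Koszul cohomology and Hodge symmetry, an idea taken from Nori's connectivity theorem \cite{Nori}. We also need to find special members in large $\GL$-invariant families of forms. For earlier work on the structure of such families, see \cite{BDE}.

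\subsection*{Outline of Paper}
Section \ref{sec-eq} contains the examples, the equations, and the case of codimension at most $n$. Section \ref{sec-koszul} gives criteria for the vanishing of cohomology. In Section \ref{sec-forms} we check these criteria on large families of forms. Section \ref{sec-kplanes} proves the main results.

\section{The case of small codimension}\label{sec-eq}

\subsection{Examples}
Conical hyperplane sections give the standard examples for lines (see \cite{BR}). They work equally well for $k$-planes. Recall that a hypersurface of degree $d\ge3$ contains $k$-planes whenever their expected dimension is nonnegative \cite{DM}.

\begin{proposition}\label{prop-example}
Suppose $d\ge3$, $n<N$ and $(k+1)(n-k)\ge M$. Then the $k$-planes on the Fermat hypersurface exceed the expected dimension by at least $N-n$.
\end{proposition}
\begin{proof}
If $\omega^d=-1$, the section of $V(z_0^d+\dots+z_n^d)$ by $z_0=\omega z_1$ is a cone over a hypersurface in $\PP^{n-2}$. The $k$-planes through its vertex form a family of dimension at least
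\[ k(n-1-k)-L=(k+1)(n-k)-M+(N-n). \qedhere \]
\end{proof}

Under (H) the proposition applies to $n=N-1$. For $n=N$, Theorem \ref{thm-intro} shows that the families given by different vertices are unions of components, so $F_k(X)$ is reducible.

\subsection{Equations for the Fano scheme}
Let $m=n+1$ and $V=\CC^m$, and let $X=V(f)$ be smooth. We regard $f$ as a linear function on $S^dV$. Let $U$ have basis $u_0,\dots,u_k$, and put $\aA=\operatorname{Hom}(U,V)$. We write $A\in\aA$ as $(p_0,\dots,p_k)$, where $p_i=Au_i$. Each form $\lambda\in S^dU$ gives a polynomial
\[ f_\lambda(A)=f(A\lambda) \]
of degree $d$ on $\aA$. The image of $A$ lies in the cone over $X$ exactly when all the $f_\lambda$ vanish at $A$. For a monomial $u^\alpha$ we write $f_\alpha$.

Let $T\subset\GL(U)$ be the diagonal torus. Then $H_T^*(\aA)=R=\CC[x_0,\dots,x_k]$, where $x_i$ is the class of a linear condition on $p_i$. The divisor $V(f_\alpha)$ has class $\chi_\alpha=\sum\alpha_ix_i$, and no two of these linear forms are proportional. Put
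\[ E=\prod_\alpha\chi_\alpha,\qquad E_i=\prod_{\alpha_i>0}\chi_\alpha,\qquad W_i=V(f_\alpha:\alpha_i>0). \]
We say that $P\in R$ is \emph{supported on} a closed $T$-stable set $W$ if it vanishes in $H_T^*(\aA\setminus W)$.

\subsection{Restriction to the diagonal}
Let $\Delta$ be $\PP^n$ or $X$, embedded diagonally in $(\PP^n)^{k+1}$, and let $h$ be its hyperplane class. For $a\in\CC^{k+1}$ and a tangent vector $\xi$ to $\Delta$, put $\tau_a(\xi)=(a_0\xi,\dots,a_k\xi)$. Suppose $Y\subset(\PP^n)^{k+1}$ is a smooth closed subvariety which contains $\Delta$ and is tangent to these vectors. The map $\Omega_Y|_\Delta\to\Omega_\Delta$ dual to $\tau_a$ induces a ring homomorphism
\[ \tau_a^*:\bigoplus H^q(Y,\Omega^p_Y)\to\bigoplus H^q(\Delta,\Omega^p_\Delta),\qquad \tau_a^*x_i=a_ih. \]

\begin{lemma}\label{lem-diagonal}
Suppose $\chi_\alpha(a)=0$, and $D=Y\cap V(f_\alpha)$ is a divisor which is smooth near $\Delta$. If $\eta\in H^{c,c}(Y)$ vanishes on $Y\setminus D$, then $\tau_a^*\eta=0$.
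\end{lemma}
\begin{proof}
Take a log resolution $(\tilde Y,\tilde D)$ of $(Y,D)$ which is an isomorphism near $\Delta$ and over $Y\setminus D$. By \cite{Deligne}, $H^c(\tilde Y,\Omega^c(\log\tilde D))$ is the $c$-th graded piece of the Hodge filtration on $H^{2c}(Y\setminus D)$, so $\eta$ maps to zero in it. It thus suffices to extend $\tau_a^*$ to a map $\Omega_Y(\log D)|_\Delta\to\Omega_\Delta$.

Near $\Delta$, the divisor $D$ has the local equations $g_\ell=f_\alpha/\prod\ell(p_i)^{\alpha_i}$ for $\ell\in V^*$. In the chart $\ell=1$, at the point $p\in\Delta$, we have
\[ \dd g_\ell(\tau_a\xi)=\chi_\alpha(a)f(\xi p^{d-1})=0. \]
Also $\tau_a^*\,\dd\log(g_\ell/g_{\ell'})=\chi_\alpha(a)\,\dd\log(\ell'/\ell)=0$. Hence the rule $\dd\log g_\ell\mapsto0$ gives a well-defined extension.
\end{proof}

\begin{proposition}\label{prop-small}
Let $P\in R$ be homogeneous.
\begin{enumerate}
\item[(a)] If $P$ is supported on $V(f_\alpha)$ and $\deg P\le n$, then $\chi_\alpha$ divides $P$.
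\item[(b)] If $P$ is supported on $W_i$ and $\deg P\le n+k-1$, then $P\in(E_i,x_i^m)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Take $Y=(\PP^n)^{k+1}$ and $\Delta=\PP^n$. If $\alpha_l>0$, the derivative of $f_\alpha$ with respect to $p_l$ at a point of $\Delta$ is a nonzero multiple of the gradient of $f$. So $D$ is smooth near $\Delta$. Lemma \ref{lem-diagonal} gives $P(a)h^{\deg P}=0$, and hence $P(a)=0$, whenever $\chi_\alpha(a)=0$.

(b) We may take $i=0$. Put $\psi_j=(d-1)x_0+x_j$. Let $W'$ be the subvariety of $\{p_0\ne0\}$ defined by $f(p_0^{d-1}p_j)=0$ for $0\le j\le k$. It contains $W_0\cap\{p_0\neq0\}$. It is a vector bundle over the punctured cone over $X$, so $H_T^*(W')=H^*(X)[x_1,\dots,x_k]$. By the Thom isomorphism, the image of $P$ in $R/(x_0^m)$ is the pushforward of a class $\eta\in H^*_T(W')$ which vanishes off $W_0$. Write $\eta=Q+\eta'$, where $Q\in R$ and $\eta'$ has coefficients in the primitive cohomology of $X$. Then
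\[ P\equiv\psi_0\cdots\psi_kQ \pmod{x_0^m},\qquad \deg Q\le n-2. \]

The factors of $E_0$ other than the $\psi_j$ are the $\chi_\alpha$ with $1\le\alpha_0\le d-2$. Fix such an $\alpha$, and choose $l\ge1$ with $\alpha_l>0$. Let $Y\subset(\PP^n)^{k+1}$ be defined by the equations of $W'$ with $j\ne l$, and let $\Delta=X$. Then $Y$ is smooth and tangent to the vectors $\tau_a(\xi)$. Since $p_l$ is unconstrained on $Y$, the divisor $D$ is smooth near $\Delta$. The pushforward $\psi_l\eta$ of $\eta$ to $Y$ vanishes off $D$. Apply Lemma \ref{lem-diagonal} to its $(c,c)$ component, where $c=\deg Q+1\le n-1$. As $h$ kills primitive classes, we obtain $\psi_l(a)Q(a)=0$ whenever $\chi_\alpha(a)=0$. So $\chi_\alpha$ divides $Q$.
\end{proof}

For $k=1$, part (a) gives another proof of the de Jong--Debarre Conjecture: a family of lines in $X$ of codimension at most $n$ has a nonzero class with $d+1$ linear factors.

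\section{Koszul cohomology}\label{sec-koszul}

A form $\mu\in S^{d-1}U$ gives $m$ polynomials $A\mapsto f(v\cdot A\mu)$ on $\aA$, where $v$ runs over a basis of $V$. The \emph{Koszul complex} of a tuple $(\mu_1,\dots,\mu_r)$ is the cohomological Koszul complex of the resulting $rm$ polynomials. The \emph{weight} of an element is its polynomial degree plus its exterior degree, so the differential raises the weight by $d$.

We call a tuple \emph{$c$-acyclic} if its Koszul cohomology $H^j$ vanishes in all weights at most $cd$, for every $j\le2c$. We call $\lambda\in S^dU$ $c$-acyclic if the tuple of its partial derivatives is. The complex of that tuple is $(\Omega^\bullet_\aA,\dd f_\lambda\wedge)$.

\begin{lemma}\label{lem-semicont}
The set of tuples which are not $c$-acyclic is closed. It is stable under arbitrary linear substitutions in $U$, under invertible linear combinations of the entries, and under deleting entries.
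\end{lemma}
\begin{proof}
Acyclicity is the exactness of finitely many complexes of finite-dimensional spaces, so it is an open condition. It is unchanged by invertible substitutions and combinations, and every substitution is a limit of invertible ones. Finally, the complex of a tuple is filtered by copies of the complex of any subtuple, shifted upwards in degree and weight.
\end{proof}

\begin{lemma}\label{lem-hodge}
If $\lambda\ne0$ is $c$-acyclic, then in degrees at most $2c$ the cohomology $H^*(\aA,\aA\setminus V(f_\lambda))$ is spanned by the class of the divisor $V(f_\lambda)$.
\end{lemma}
\begin{proof}
Put $g=f_\lambda$ and $O=\PP(\aA)\setminus V(g)$. Since $H^*(\aA\setminus V(g))=H^*(O)\otimes H^*(\CC^*)$, we must show that $H^j(O)=0$ for $0<j<2c$. The Hodge types $(p,q)$ of $H^j(O)$ are symmetric and satisfy $p+q\ge j$. It is therefore enough to show that step $\lceil j/2\rceil$ of the Hodge filtration is zero.

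The Hodge filtration is contained in the pole order filtration (\cite{DD}, \cite[Chapter 6]{Dimca}). So a class in this step is represented by a closed form $\omega/g^t$ with $t\le\lfloor j/2\rfloor+1\le c$. Here $\omega$ is a polynomial $j$-form of weight $td$ killed by the Euler contraction $\iota$. Closedness means $g\,\dd\omega=t\,\dd g\wedge\omega$, so $\dd g\wedge\dd\omega=0$. By acyclicity, $\dd\omega=\dd g\wedge\eta$ for a $j$-form $\eta$ of weight $(t-1)d$. Contracting gives
\[ td\,\omega=d\cdot g\eta-\dd g\wedge\iota\eta. \]
If $t>1$, we can lower the pole order by subtracting a multiple of $\dd(\iota\eta/g^{t-1})$. If $t=1$, then $\eta=0$ and so $\omega=0$.
\end{proof}

We now estimate the weights for three kinds of monomial tuples. Different letters stand for different members of a basis of $U$, and also for their images in $V$.

\begin{lemma}\label{lem-weights}
\begin{enumerate}
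\item[(a)] The form $q_1^d+\dots+q_r^d$ is $c$-acyclic if $2c<rm$.
\item[(b)] Let $a,e\ge1$ with $a+e=d-1$, and let $s\ge2$. For the tuple $(q_l^ap_{li}^e)_{l\le\rho,\,i\le s}$, every weight of $H^j$ is at least $e(\rho sm-j)/(s-1)$.
\item[(c)] Let $d_l,e_l\ge1$ with $d_l+e_l=d-1$. For the tuple $(y^{d-1},z^{d-1},y^{d_1}p^{e_1},z^{d_2}p^{e_2})$, every weight of $H^j$ is at least $(3m-j)(2d-d_1-d_2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may ignore variables which do not occur. Part (a) holds because the partial derivatives of $f$ form a regular sequence. For the rest we use two facts.

First, the polynomials attached to $q^ap^e$ define a cone in $V\times V$ which meets the diagonal only at $0$. This cone has dimension at most $m$. So over a scheme point of codimension $b$ in either factor, these polynomials generate an ideal of height at least $m-b$.

Second, let $C$ be a bounded complex of finite free $\CC[V]$-modules with $H^j(C)\ne0$. Then there is a scheme point $x$, of some codimension $b$, with $H^{j-b}(C\otimes\CC(x))\ne0$. To see this, tensor $C$ with the minimal injective resolution of $\CC[V]$. Its $b$-th term is the sum of the injective hulls of the residue fields in codimension $b$, and each hull is a union of modules of finite length over the local ring.

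In the gradings below, each exterior generator has minus the degree of its polynomial, so that the differential preserves degrees.

(b) By the K\"unneth formula we may take $\rho=1$. Grade by degree in the $p_{1i}$, and suppose $H^j\ne0$ in degree $w$. The part of degree $w$ is a complex of finite free $\CC[q]$-modules. Choose $x$ and $b$ as above. The first fact gives $j-b\ge s(m-b)$, that is, $b\ge(sm-j)/(s-1)$. The term of exterior degree $j-b$ is nonzero, so $w+(j-b)e\ge0$. A class in $H^j$ of degree $w$ therefore has polynomial degree at least $w+je\ge be$.

(c) Grade by the degrees in $(y,z)$ and in $p$, and suppose $H^j\ne0$ in bidegree $(v,w)$. Dividing by the regular sequence attached to $y^{d-1},z^{d-1}$ shows that $i=j-2m\ge0$ and $w\ge-ie$, where $e=\max\{e_1,e_2\}$. The part of degree $v$ is a complex of finite free $\CC[p]$-modules. Choose $x$ and $b$ as above. The same regular sequence shows that $b\le i$.

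Over $\CC(x)$ the Koszul complex is a tensor product of a complex in $y$ and a complex in $z$. In the $l$-th factor, after taking linear combinations, there is a regular sequence made of $m-b$ generators of degree $d_l$ and $b$ generators of degree $d-1$. Dividing by it, we see that the $j_l$-th cohomology of this factor lies in degrees at least $(m-b)e_l-j_l(d-1)$. Hence $v\ge(m-b)(e_1+e_2)-(j-b)(d-1)$. The polynomial degree of our class is
\[ v+w+j(d-1)\ge(m-b)(e_1+e_2)-(i-b)e\ge(m-i)(e_1+e_2). \]
Adding $j\ge2(m-i)$ gives the claim.
\end{proof}

\section{Invariant families of forms}\label{sec-forms}

An \emph{invariant variety} is a closed irreducible $\GL(U)$-stable subset of $S^dU$. It is stable under all linear substitutions. In particular, if it is not $\{0\}$, it contains all $d$-th powers. This section is devoted to the following result.

\begin{theorem}\label{thm-forms}
Assume {\rm(H)} and $n\ge N$. Let $Z$ be an invariant variety of dimension $N+\kappa$, where $\kappa\ge2$. Then either every member of $Z$ has a linear factor, or a general member of $Z$ is $(m+\kappa)$-acyclic.
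\end{theorem}

\subsection{Tangent spaces}
Let $Z$ be any invariant variety, and write $U=U_r\oplus U'$ with $\dim U_r=r$. The set $Z_r=Z\cap S^dU_r$ is the image of $Z$ under any projection $U\to U_r$, so it is an invariant variety. For a general $\lambda\in Z_r$ and $0\le j\le d$, put
\[ I_j=\{Q\in S^jU_r:\ Q\cdot S^{d-j}U_r\subset T_\lambda Z_r\},\qquad t_r=\dim I_1. \]
The $I_j$ are graded pieces of an ideal.

\begin{lemma}\label{lem-tangent}
Suppose $d\ge3$.
\begin{enumerate}
\item[(a)] We have $\dim Z\le\sum_j\dim I_j\cdot\dim S^{d-j}U'$.
\item[(b)] For $2j\le d$, the affine space $\lambda+I_j^2S^{d-2j}U_r$ lies in the fiber of the Gauss map of $Z_r$ through $\lambda$.
\item[(c)] If $Z_{r-1}\ne S^dU_{r-1}$, then $t_r\le t_{r-1}\le r-2$. If moreover $t_r=t_{r-1}$, then $\lambda+I_1S^{d-1}U_r\subset Z_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $\xi\in T_\lambda Z$ as $\sum\xi_\gamma u'^\gamma$, with $\xi_\gamma$ a form in $U_r$ and $u'^\gamma$ a monomial in a basis of $U'$. Substituting arbitrary $\ell_i\in U_r$ for the $u'_i$ maps $Z$ to $Z_r$ and fixes $\lambda$. So $\sum\xi_\gamma\ell^\gamma\in T_\lambda Z_r$. Scaling the $\ell_i$ shows that each term lies in $T_\lambda Z_r$. The products $\ell^\gamma$ span $S^{|\gamma|}U_r$, so $\xi_\gamma\in I_{d-|\gamma|}$.

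(b) Let $Q,Q'\in I_j$ vary with $\lambda$, and fix $\nu\in S^{d-2j}U_r$. By the Leibniz rule, every derivative of the vector field $QQ'\nu$ is tangent to $Z_r$. So $QQ'\nu$ lies in the kernel of the second fundamental form. The closure of a general fiber of the Gauss map is a linear space whose tangent space is this kernel \cite{GH}.

(c) Neither $Z_{r-1}$ nor $Z_r$ is the whole space, so $t_{r-1}\le r-2$ and $t_r\le r-1$. For a general $\ell\in U_r$, the map $\pi:U_r\to U_r/\ell\cong U_{r-1}$ sends $\lambda$ to a general point of $Z_{r-1}$ and embeds $I_1(\lambda)$ in $I_1(\pi\lambda)$. Hence $t_r\le t_{r-1}$.

If equality holds, then $I_1(\lambda)+\CC\ell$ is a function of $\pi\lambda$. Take $\xi=u\ell_1\cdots\ell_{d-1}$ with $u\in I_1$ and the $\ell_i$ general. The derivative of $I_1$ along $\xi$ is a map $I_1\to U_r/I_1$. Its image lies in the span of $\ell_1$ and in the span of $\ell_2$, so it is zero. Such $\xi$ span $I_1S^{d-1}U_r$. Thus $I_1$ is constant along the distribution $I_1S^{d-1}U_r$ on $Z_r$, and the claim follows by integrating.
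\end{proof}

For the rest of this section, let $Z$ be as in Theorem \ref{thm-forms} and put $c=m+\kappa$. Since acyclicity is open, we may assume that \emph{no member of $Z$ is $c$-acyclic}.

\subsection{The case of small families}
Suppose $\kappa\le N/10$. This always holds if $d\ge10k$, because $\kappa\le L$. Of (H) we use only that $k\ge3$ and $d\ge30$.

Write $U=\CC z\oplus\Lambda$ and $\Lambda=\CC y\oplus\Gamma$, and let $p\in\Gamma$ be nonzero. Since $2c<3m$, Lemma \ref{lem-weights}(a) shows that $z^d+y^d+p^d\notin Z$. Put
\[ Z^\flat=\{\lambda'\in S^d\Lambda:z^d+\lambda'\in Z\},\qquad\beta=\dim Z^\flat,\qquad b(j)=\dim S^j\Lambda=\binom{j+k-1}{k-1}. \]
The function $b$ is convex. The components of $Z^\flat$ are invariant varieties in $S^d\Lambda$. As $Z$ has codimension $b(d)-\kappa$, we have $\beta\ge\kappa$.

\begin{lemma}\label{lem-linear}
If $\beta\le k$, then every member of $Z$ has a linear factor.
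\end{lemma}
\begin{proof}
In this case $Z^\flat$ consists of $d$-th powers. Take $r=3$, and let $h(j)$ be the codimension of $I_j$. The variety $Z_3$ meets the affine space $z^d+S^d\CC^2$ in dimension $2$, so $h(d)\ge d-1$. By Macaulay's theorem, $h(j)\le j$ implies $h(j+1)\le h(j)$. Therefore $h(d-1)\ge d-1$, and $h(j)\ge j+1$ for $j\le d-2$.

Put $w_j=\dim S^{d-j}\CC^{k-2}$, so that $L=\sum(j+1)w_j$. Lemma \ref{lem-tangent}(a) gives $\sum h(j)w_j\le L-2$. Since $w_d=1$ and $w_{d-1}=k-2$, it follows that
\[ \sum_{j\le d-2}(h(j)-j-1)w_j\le k-2. \]
So $h(j)>j+1$ for at most one $j\le d-2$.

Suppose $I_1=0$. Then $h(1)=3$, so $\dim I_2=3$ and $\dim I_3=6$. The net $I_2$ has no common factor, since such a factor would lie in $I_1$. So it contains two coprime quadrics. Their ideal is saturated and has dimension $6$ in degree $3$. It must then contain $I_2$, which is absurd.

Hence there is a nonzero $u\in I_1$. Modulo $u$, the space $T_\lambda Z_3$ has dimension $d+1-h(d)\le2$. It contains all linear multiples of the partial derivatives of $\lambda$, so these derivatives are proportional modulo $u$. If $u\nmid\lambda$, this forces $\lambda\equiv v^d\pmod{u^2}$ for some basis $u,v,w$ of $U_3$. By Lemma \ref{lem-tangent}(b), $Z$ then contains $v^d+u^2w^{d-2}$, contrary to our description of $Z^\flat$. So $u\mid\lambda$. Thus every plane section of every member of $Z$ contains a line, and Bertini's theorem finishes the proof.
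\end{proof}

We now assume $\beta>k$ and look for a contradiction.

\begin{lemma}\label{lem-beta}
We have $\beta\le b(d-2)+k-1$.
\end{lemma}
\begin{proof}
Let $Y$ be a component of $Z^\flat$. The variety $Y_2$ misses $y^d+p^d$, so some linear function $\phi\ne0$ kills its tangent space at a general point $\lambda$. Suppose $\phi$ is not a multiple of an evaluation. Then the pairing $\phi(QQ')$ between degrees $j$ and $d-j$ has rank at least $2$ for $0<j<d$. So $\dim I_j\le j-1$ for these $j$, while $I_0=0$ and $\dim I_d\le d$. Lemma \ref{lem-tangent}(a) gives $\dim Y\le b(d-2)+1$.

If $\phi$ is evaluation at a point, then $\lambda$ has a double root there, because the tangent space contains $\mathfrak{gl}_2\lambda$. By Bertini's theorem, the members of $Y$ have a square factor $g^2$. If $\deg g=i$, convexity gives $\dim Y\le b(i)+b(d-2i)-1\le b(1)+b(d-2)-1$.
\end{proof}

Put $\sigma=\lceil4d\kappa/N\rceil$, so that $1\le\sigma\le d/2$.

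\begin{lemma}\label{lem-slice}
Let $a'\ge1$ and $a+a'\le d-\sigma$. Suppose $y^d+\lambda_1\in Z^\flat$, where $\lambda_1\ne0$ has degree at most $a$ in $y$. Then
\begin{equation}\label{eq-slice}
b(d-1-a')+\beta+\epsilon\ge b(d-1)+\kappa
\end{equation}
with $\epsilon=a'$. If the leading coefficient of $\lambda_1$ is not a power of a linear form, then \eqref{eq-slice} also holds with $\epsilon=d/2$.
\end{lemma}
\begin{proof}
Let $y^{d_1}\mu_1$ be the leading term of $\lambda_1$. We have $d_1\ge1$, since otherwise $Z$ would contain $z^d+y^d+p^d$. Write $\mu_1$ as a power of a form $g$ which is not itself a proper power. The forms algebraically dependent with $\mu_1$ are the scalar multiples of powers of $g$. So we can choose subspaces $H_j\subset S^{d-j}\Gamma$ for $1\le j\le a'$, of total codimension at most $\epsilon$, whose nonzero members are all algebraically independent of $\mu_1$. The space $H=\bigoplus z^jH_j$ has dimension at least $b(d-1)-b(d-1-a')-\epsilon$.

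Every component of $Z\cap(z^d+S^d\Lambda+H)$ has dimension at least $\dim H+\kappa$. If \eqref{eq-slice} fails, this exceeds $\beta$. Then $z^d+y^d+\lambda_1$ is a limit of points of this intersection with nonzero $H$-component. Rescale $z$ so that the $H$-components have norm one, and pass to a subsequence along which they tend to some $\lambda_2\ne0$. The scaling factors tend to infinity. After dividing the $z$-derivative by a constant, the tuples of partial derivatives therefore tend to
\[ \bigl(z^{d-1},\ \partial_y(y^d+\lambda_1),\ \partial_\Gamma(\lambda_1+\lambda_2)\bigr), \]
where $\partial_\Gamma$ runs over the derivatives in the variables of $\Gamma$.

Let $z^{d_2}\mu_2$ be the leading term of $\lambda_2$. Substitute $(t^{d_2}y,t^{d_1}z)$ for $(y,z)$, rescale the entries, and let $t\to\infty$. The limit is
\[ \bigl(z^{d-1},\ y^{d-1},\ y^{d_1}\partial_\Gamma\mu_1+z^{d_2}\partial_\Gamma\mu_2\bigr). \]
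The Jacobian matrix of $(\mu_1,\mu_2)$ has generic rank $2$. So a general projection $\Gamma\to\CC p$, followed by linear combinations, yields the tuple of Lemma \ref{lem-weights}(c), with $d_1+d_2\le d-\sigma$. For $j\le2c$, its weights are at least $(m-2\kappa)(d+\sigma)$. This exceeds $cd$, because $m\sigma>4d\kappa\ge\kappa(3d+2\sigma)$. The tuple is thus $c$-acyclic, which contradicts Lemma \ref{lem-semicont}.
\end{proof}

We need the inequalities
\begin{align}
(\sigma-1)N/(4d)&\ge b(\sigma)+d\qquad\text{if }2\le\sigma\le d/2,\label{eq-n1}\\
b(d-2)-b(d-3)&\ge b(3)+d/2\ge b(2)+2(k-1)+d/2.\label{eq-n2}
\end{align}
For $k=3$, we have $N\ge4d(d+6)$, and $(\sigma-1)(d+6)\ge\binom{\sigma+2}{2}+d$ by induction on $\sigma$. Passing from $k$ to $k+1$ multiplies $N$ by $1+\frac{d-1}{k+1}$ and $b(\sigma)$ by the smaller number $1+\frac{\sigma}{k}$. This proves \eqref{eq-n1}. The first inequality of \eqref{eq-n2} reads $d-1\ge10+d/2$ for $k=3$. Passing to $k+1$ multiplies its left side by $1+\frac{d-2}{k-1}$ and $b(3)$ by $1+\frac3k$. The second holds because $b(3)-b(2)=\binom{k+1}{3}$.

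Let $a\ge0$ be minimal with $b(d-1-a)<\beta$. Since $\beta>b(1)$, we have $a\le d-2$. The forms $y^d+\lambda_1$ with $\deg_y\lambda_1\le a$ make up an affine space of codimension $b(d-1-a)$ in $S^d\Lambda$. Every component of $Z^\flat$ contains $y^d$, so $Z^\flat$ contains such a form with $\lambda_1\ne0$. As in Lemma \ref{lem-slice}, this forces $a\ge1$. By minimality, $\beta\le b(d-a)$. We show that \eqref{eq-slice} fails in every case.

\emph{Case 1: $\sigma\ge2$.} By \eqref{eq-n1}, $\kappa>b(\sigma)+d$. In particular $b(d-a)>b(\sigma)$, so $a'=d-\sigma-a\ge1$. By convexity, the left side of \eqref{eq-slice} is at most
\[ b(a+\sigma-1)+b(d-a)+d\le b(\sigma)+b(d-1)+d<b(d-1)+\kappa. \]

\emph{Case 2: $\sigma=1$ and $a\ge3$.} Take $a'=d-1-a$. The left side is at most $b(a)+b(d-a)+d-1-a$. This is convex in $a$, and by \eqref{eq-n2} it is at most $b(d-1)$ for $a=3$ and for $a=d-2$.

\emph{Case 3: $\sigma=1$ and $a\le2$.} We use Lemma \ref{lem-slice} with $(2,d-3)$ in place of $(a,a')$. If $\beta\le b(d-3)+2(k-1)$, then the left side is at most $b(d-1)$ by \eqref{eq-n2}. Otherwise we can impose $2(k-1)$ further linear conditions on a nonzero $\lambda_1$ with $\deg_y\lambda_1\le2$. We require its coefficients of $y$ and $y^2$ to lie in subspaces of codimension $k-1$ containing no nonzero power of a linear form. Then we may take $\epsilon=d/2$. By Lemma \ref{lem-beta} and \eqref{eq-n2}, the left side is at most
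\[ b(2)+b(d-2)+k-1+d/2\le b(d-1). \]

This proves Theorem \ref{thm-forms} for $\kappa\le N/10$.

\subsection{The case of large families}\label{sec-large}
Now suppose $\kappa>N/10$, so that $k>d/10$. We reach a contradiction once $d$ is at least an absolute constant, which we take as $d_0$. Put
\[ \theta=\frac NM=\frac d{d+k},\qquad\delta=\frac{\dim Z}{N},\qquad\varepsilon=10^{-4}. \]
Then $11/10<\delta\le1/\theta\le11k/d$ and $c\le\delta m$.

For a given $r$, consider the closure of the set of tuples $(I_j)_j$ in a product of Grassmannians. It is stable under $\GL(U_r)$, so it contains a Borel-fixed point $J=(J_j)_j$. Thus $J$ is a monomial ideal in a basis $q_1,\dots,q_r$, stable under replacing a variable by an earlier one. For $a\ge1$, let $\rho(a)$ be the number of $i$ with $q_i^a\in J$. If $\rho(a)<r$, every monomial in $J$ of degree at most $a$ involves one of $q_1,\dots,q_{\rho(a)}$.

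Choose a monomial in $S^dU$ uniformly at random. Lemma \ref{lem-tangent}(a) says that
\begin{equation}\label{eq-prob}
\delta\theta\le\Pr(\text{its factor in $q_1,\dots,q_r$ lies in }J).
\end{equation}
We also use that the closed cone $Z_r$ contains the direction space of every affine space in it. Such containments pass from the $I_j$ to their limits $J_j$.

\emph{Case 1: $\delta\theta\ge\varepsilon$.} Fix an integer $s\ge3$ such that $\gamma=\frac{s+1}{s-1}$ satisfies
\[ \gamma':=\gamma\,(1+\exp(-\varepsilon/6))/2<1. \]
Put $\rho_0=\lfloor\gamma\delta\rfloor+1$, $r=(s+1)\rho_0$, $a=\lfloor d/(4s)\rfloor$ and $e=d-1-2a$. For large $d$ we have $r\le33(s+1)k/d\le k$ and $e\ge d(s-1)/s$. Let $\rho=\rho(a)$.

Suppose $\rho\ge\rho_0$, and rename the last $s\rho_0$ variables $p_{li}$. By Lemma \ref{lem-tangent}(b), $Z$ contains
\[ \sum_{l\le\rho_0}\sum_{i\le s}q_l^{2a}p_{li}^{d-2a}. \]
Apply Lemma \ref{lem-weights}(b) to its derivatives in the $p_{li}$. Since $e\rho_0sm>(s+1)cd\ge(s-1)cd+2ce$, this form is $c$-acyclic, contrary to assumption.

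So $\rho\le\gamma\delta\le2/\theta$. The expected degree of a monomial in $q_1,\dots,q_r$ is $rd/(k+1)\le33(s+1)$, so this degree exceeds $a$ with probability $O(1/d)$. Also $\sum_{i<\rho}\bigl(\frac d{d+k-i}-\theta\bigr)=O(1/d)$. The implied constants are absolute. Hence \eqref{eq-prob} gives
\[ \delta\theta\le1-\prod_{i<\rho}\Bigl(1-\frac d{d+k-i}\Bigr)+O(1/d)=\theta\sum_{0\le i<\rho}(1-\theta)^i+O(1/d). \]
For large $d$ this forces $\rho\theta\ge\varepsilon/2$. It also forces $\rho\ge2$, because $\delta\theta-\theta\ge\varepsilon/11$. At least half of the terms in the sum then have $i\ge\rho/3$, and each of these is at most $\exp(-\varepsilon/6)$. So $\delta\theta\le\gamma'\delta\theta+O(1/d)$, which is false for large $d$.

\emph{Case 2: $\delta\theta<\varepsilon$.} Put $r_0=\lfloor2\delta\rfloor+1$, so that $2r_0\le6\delta\le k$. By Lemma \ref{lem-weights}(a), $Z$ contains no sum of $r_0$ powers of independent linear forms. Lemma \ref{lem-tangent}(c) gives $r_0>t_{r_0}\ge\dots\ge t_{2r_0}\ge0$. So we can choose $r_0<r\le2r_0$ with $t_r=t_{r-1}$. Put $t=t_r$ and $\rho=\rho(2)\ge t$. By Lemma \ref{lem-tangent}(b) and (c),
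\[ Z_r\supset J_1S^{d-1}U_r+J_2^2S^{d-4}U_r. \]
This space contains $q_1^d+\dots+q_\rho^d$. We remain in it if we replace $q_i^d$ by $(q_i+q_{\rho+i})^d-q_{\rho+i}^d$ for all $i\le\min\{t,r-\rho\}$. The result is a sum of $\min\{t+\rho,r\}$ independent powers. Hence $t+\rho\le2\delta$.

A given monomial of degree $j$ divides the random monomial with probability $\prod_{i<j}\frac{d-i}{d+k-i}$. This is at most $\theta^j$, and it is at least $\theta^2/2$ for $j=2$. A monomial of $J$ which involves none of $q_1,\dots,q_t$ either has degree at least $3$, or has degree $2$ and involves one of $q_{t+1},\dots,q_\rho$. By \eqref{eq-prob} and inclusion--exclusion,
\[ \delta\theta\le t\theta-\tfrac12\tbinom t2\theta^2+(\rho-t)r\theta^2+2r^3\theta^3. \]
Now $0\le\rho-t\le2(\delta-t)$, $r\le6\delta$ and $r\theta\le1/4$. Therefore
\[ \tfrac12(\delta-t)+\tfrac12\tbinom t2\theta\le432\,\delta^3\theta^2. \]
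If $\delta-t\ge\delta/11$, this gives $1/22\le432\varepsilon^2$. Otherwise $t>10\delta/11>1$, so $\binom t2\ge t^2/4\ge\delta^2/5$, and we get $1/10\le432\varepsilon$. Both conclusions are false. This completes the proof of Theorem \ref{thm-forms}.\qed

\section{Expected dimension of $k$-planes}\label{sec-kplanes}

\subsection{Dimension}
A Borel--Moore homology class of degree $j$ is \emph{pure} if it has the lowest possible weight $-j$. Algebraic cycle classes are pure. We use three consequences of mixed Hodge theory (\cite{Deligne}, \cite[\S7]{Jannsen}):
\begin{itemize}
\item A pure class on an open subset extends to a pure class.
\item A pure class which vanishes on an open subset comes from a pure class on the complement.
\item Pure classes lift to pure classes under proper surjections.
\end{itemize}
These hold $T$-equivariantly, by taking algebraic approximations to the Borel construction.

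\begin{theorem}\label{thm-class}
Assume {\rm(H)} and $n\ge N$. Let $B\subset F_k(X)$ be a subvariety of codimension $c<n+L$ in $\gG(k,n)$. Then $[B]$ is divisible by $c_M(S^d\mathcal S^*)$ in $H^*(\gG(k,n))$.
\end{theorem}
\begin{proof}
Let $\hat B\subset\aA$ be the closure of the set of maps whose image belongs to $B$. Its class $P\in R$ is symmetric of degree $c$. Substituting the Chern roots of $\mathcal S^*$ for the $x_i$ turns $P$ into $[B]$ and $E$ into $c_M(S^d\mathcal S^*)$.

Let $\PP$ be the space of lines in $S^dU$. For a $T$-variety $Y$ over $\PP$, let $\dD_Y\subset\aA\times Y$ be the divisor $f_\lambda(A)=0$, and let $\zeta\in H^2_T(Y)$ be its class. We have
\[ H_T^*(\PP)=R[\zeta]\Big/\prod_\alpha(\zeta-\chi_\alpha),\qquad H_T^*(\PP)/(\zeta)=R/(E). \]

\emph{Step 1.} We claim that, modulo $\zeta$, the class $P\in H_T^*(\PP)$ is a sum of terms $g_*\eta$. Here $\eta\in H^*_T(Y)$ vanishes on $(\aA\times Y)\setminus\dD_Y$, and $g:Y\to\PP$ is one of the following:
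\begin{enumerate}
\item[(i)] an equivariant resolution of a subvariety of codimension at least $L-1$;
\item[(ii)] the multiplication map $\PP(U)\times\PP(S^{d-1}U)\to\PP$.
\end{enumerate}

The cycle $\hat B\times\PP$ lies in $\dD_\PP$ and has class $P$. So there is a minimal closed $\GL(U)$-stable set $\Sigma\subset\PP$ such that $P$ comes, modulo $\zeta$, from a pure equivariant class $\Theta$ on $\dD_\Sigma$. Suppose a component $\Sigma_1$ of $\Sigma$ has codimension $L-\kappa$ with $\kappa\ge2$, and does not lie in the image of (ii). By Theorem \ref{thm-forms}, its general point is $(m+\kappa)$-acyclic. Choose a smooth, dense, $\GL(U)$-stable open set $Y\subset\Sigma_1$ of such points which misses the other components. By \cite{Verdier}, we may also assume that $(\aA\times Y)\setminus\dD_Y$ is a topological fiber bundle over $Y$.

The restriction of $\Theta$ to $\dD_Y$ is a cohomology class on $\aA\times Y$ with supports in $\dD_Y$. Its degree is $2(c-L+\kappa)\le2(m+\kappa)$. By Lemma \ref{lem-hodge} and the Leray spectral sequence, it equals $\eta_0\cdot[\dD_Y]$ for a unique $\eta_0\in H_T^*(Y)$. The class $\eta_0$ is pure, so it extends to an equivariant resolution $\tilde Y$ of $\Sigma_1$. Subtract the pushforward of $\eta_0\cdot[\dD_{\tilde Y}]$ from $\Theta$. This changes the image of $\Theta$ in $H_T^*(\PP)$ by a multiple of $\zeta$. The new class comes from a pure class on $\dD_{\Sigma\setminus Y}$, contradicting minimality.

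So $\Sigma$ is covered by the images of finitely many maps of types (i) and (ii). Lifting $\Theta$ proves the claim.

\emph{Step 2.} Let $g$ be of type (i), so that $\eta$ has cohomological degree at most $2n$. Let $C$ be a component of $Y^T$ lying over the monomial $u^\alpha$. The class $\eta|_C\in R\otimes H^*(C)$ vanishes on $(\aA\setminus V(f_\alpha))\times C$. By the K\"unneth formula and Proposition \ref{prop-small}(a), it is divisible by $\chi_\alpha$. The localization formula \cite{AB} gives
\[ (g_*\eta)|_{[u^\alpha]}=c_{\mathrm{top}}(T_{[u^\alpha]}\PP)\sum_C\int_C\frac{\eta|_C}{c_{\mathrm{top}}(N_{C/Y})}. \]
The scalars in $T$ act trivially on $Y$. So the denominators are products of linear forms whose coefficients sum to zero, and they are prime to $\chi_\alpha$. Hence $\chi_\alpha$ divides $(g_*\eta)|_{[u^\alpha]}$ for every $\alpha$. This means that $g_*\eta$ is zero in $R/(E)$.

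\emph{Step 3.} Let $g$ be of type (ii). Here $\dim\PP-\dim Y=L-k$, so $\eta$ has cohomological degree at most $2(n+k-1)$. Put $Y_i=[u_i]\times\PP(S^{d-1}U)$, and write $\eta|_{Y_i}\equiv P_i\pmod\zeta$ with $P_i\in R$. Both $\eta$ and $\zeta$ vanish on $(\aA\times Y_i)\setminus\dD_{Y_i}$, which is an affine bundle over $\aA\setminus W_i$. So $P_i$ is supported on $W_i$. Proposition \ref{prop-small}(b) gives $P_i\in(E_i,x_i^m)$.

Let $\Pi=\prod_{i<j}(x_i-x_j)$. By localization on $\PP(U)$, the class $\Pi\eta$ is an $R$-linear combination of the pushforwards of the $\eta|_{Y_i}$. The class of $g(Y_i)$ is $\pm E/E_i$ modulo $\zeta$. Hence $\Pi\,g_*\eta$ lies in the ideal $(x_0^m,\dots,x_k^m)$ of $R/(E)$.

\emph{Step 4.} We have shown that $\Pi P\in(E,x_0^m,\dots,x_k^m)$. Antisymmetrize this relation and divide by $\Pi$. We find that $P$ is a symmetric multiple of $E$ plus a combination of Schur polynomials whose first part is at least $m-k$. These Schur polynomials vanish on $\gG(k,n)$.
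\end{proof}

\begin{corollary}\label{cor-dim}
Assume {\rm(H)}. If $X$ is smooth and $n\ge N$, then $F_k(X)$ is a nonempty local complete intersection of dimension $(k+1)(n-k)-M$.
\end{corollary}
\begin{proof}
It is nonempty by \cite{DM}, and each component has codimension at most $M$. A component of smaller codimension would have class zero by Theorem \ref{thm-class}, since $M\le n+L$. This is impossible.
\end{proof}

\begin{corollary}\label{cor-sing}
Assume {\rm(H)}, and let $X'\subset\PP^n$ be a hypersurface of degree $d$ whose singular locus has dimension $s\ge0$. If $n\ge N+k+s$, then $F_k(X')$ has the expected dimension. The bound is optimal for every $s$.
\end{corollary}
\begin{proof}
A general linear section $X\subset\PP^{n'}$ with $n'=n-s-1$ is smooth. For $j\le k$, the scheme $F_j(X)$ has the expected dimension, by \cite{BR} if $j\le2$ and by Corollary \ref{cor-dim} otherwise. So the maps of rank $j+1$ from $U$ into the cone over $X$ have codimension $\binom{d+j}{j}+(k-j)(n'-j)$. This is at least $M$, because $n'-j\ge N$ for $j<k$. The maps into the cone over $X$ form a linear section of the cone of maps for $X'$. The latter therefore also has codimension at least $M$.

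For optimality, let $X'$ be a cone with vertex $\PP^s$ over a smooth hypersurface in $\PP^{N+k-2}$. The $k$-planes in $X'$ meeting the vertex have codimension at most $L+N-1<M$.
\end{proof}

\subsection{Irreducibility}
Following \cite{BR}, we compare $F_k(X)$ with $F_{k-1}(X)$. For a family $B$ of $j$-planes, let $\uU_B$ be the space of pairs $(\Lambda,\Phi)$ with $\Phi\in B$ and $\Lambda$ a hyperplane in $\Phi$. Call $\Phi$ \emph{free} if the partial derivatives of $f$ span $H^0(\mathcal O_\Phi(d-1))$. The points of $X$ are free, and $F_j(X)$ is smooth at every free $j$-plane.

\begin{lemma}\label{lem-free}
Suppose $F_{j-1}(X)$ is irreducible and its general member is free. If $B\subset F_j(X)$ is a subvariety and $\uU_B$ dominates $F_{j-1}(X)$, then a general member of $B$ is free.
\end{lemma}
\begin{proof}
Let $(\Lambda,\Phi)\in\uU_B$ be general. In the coordinate ring of $\Phi$, let $\ell$ be the equation of $\Lambda$, and let $J$ be the ideal of the partial derivatives of $f$. By generic smoothness, every linear syzygy of these derivatives on $\Lambda$ extends to one on $\Phi$. This says that $(J:\ell)_{d-1}=J_{d-1}$. Since $\Lambda$ is free, $(J,\ell)$ contains all forms of degree $d-1$. For an ideal generated in degree $d-1$, these two conditions imply $(d-1)$-regularity \cite[Theorem 1.10]{BS}. As $X$ is smooth, $J$ has finite colength. So $J$ contains all forms of degree $d-1$.
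\end{proof}

\begin{theorem}\label{thm-irr}
Assume {\rm(H)}. If $X$ is smooth and $n\ge N+k+1$, then $F_k(X)$ is irreducible and normal.
\end{theorem}
\begin{proof}
For $j<k$ the scheme $F_j(X)$ is irreducible, by \cite{BR} if $j\le2$ and by induction otherwise. For $j\le k$, the $j$-planes of $X$ through a given $(j-1)$-plane of $X$ are cut out in $\PP^{n-j}$ by $\binom{d+j-1}{j}<n-j$ equations. They form a connected set of positive dimension. Hence $F_k(X)$ is connected. Applying Lemma \ref{lem-free} repeatedly also shows that a general $(k-1)$-plane in $X$ is free.

Let $B\subset F_k(X)$ be a subvariety of codimension at most one. By Theorem \ref{thm-class}, $[B]$ is a positive multiple of $[B']$, where $B'$ is $F_k(X)$ or a general Pl\"ucker hyperplane section of it. In either case $\uU_{B'}$ surjects onto $F_{k-1}(X)$. Let $H_1$ and $H_2$ be the Pl\"ucker classes of $\Lambda$ and $\Phi$. The dimension of the image of $\uU_B$ in $F_{k-1}(X)$ is the largest $i$ with
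\[ H_1^iH_2^{\dim\uU_B-i}\cdot[\uU_B]>0, \]
and likewise for $B'$. So $\uU_B$ dominates $F_{k-1}(X)$. By Lemma \ref{lem-free}, $B$ meets the smooth locus of $F_k(X)$.

Thus $F_k(X)$ is a local complete intersection which is smooth in codimension one, so it is normal. Being connected, it is irreducible.
\end{proof}

\end{document}
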